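\documentclass[11pt]{article}
\usepackage[top=27mm, bottom=27mm, right=30mm, left=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\MI}{\operatorname{MI}}
\newcommand{\Opt}{\operatorname{Opt}}

\title{Exponential tail of the optimal period\\ for prevalent families in Gibbs environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

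\begin{document}
\maketitle

\begin{abstract}
Hunt and Ott conjectured in 1996 that, in a typical family of performance functions over a chaotic map, the parameters whose optimal orbit has period at least $p$ form a set of measure exponentially small in $p$. We prove this for H\"older and $C^1$ functions over expanding circle maps, and for Lipschitz functions over subshifts of finite type metrised by a Gibbs capacity. For Lipschitz functions over the doubling map the bound is $2^{-p+o(p)}$, and this rate is optimal. We also show that in a prevalent $k$-parameter family the non-periodic parameters have box dimension at most $k-1$, and that for every parameter the ergodic maximising measures have at most linear complexity. In these spaces, this answers a question of Bochi on rotation sets. The proofs involve series resembling the saturating functions used by Rible and Seuret to study traces in inhomogeneous Besov spaces.
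\end{abstract}

\section{Introduction}

A chaotic attractor contains infinitely many unstable periodic orbits, and a small feedback can keep the system close to any of them. When the performance of the system is measured by the time average of a function, one wants to know which orbit to select. Hunt and Ott \cite{HO1,HO2} studied this question numerically, and found that the best orbit is almost always periodic, with a low period. The second half of this observation is the one that matters in practice, because the number of candidate orbits grows exponentially with the period.

They formulated it as a quantitative conjecture: \emph{for a typical parametrised family of functions, the Lebesgue measure of the parameters whose optimal orbit has period $p$ or greater decreases exponentially with $p$}. Their experiments also indicated that, in a one-parameter family, the non-periodic parameters have fractal dimension zero. The exponential conjecture is recorded as open in Bochi's ICM address \cite[Section 1]{Bochi}. Our purpose is to prove both predictions for the basic expanding systems, in H\"older and $C^1$ regularity.

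We first fix the vocabulary. Let $T$ be a continuous self-map of a compact metric space $(X,d)$, and let $f\in C(X)$. Write $f^{(n)}=\sum_{i<n}f\circ T^i$, and let $\beta(f)$ be the maximum of $\int f\,d\mu$ over the invariant probability measures. A measure attaining it is \emph{maximising}. We call \emph{maximising support} of $f$ the support of an ergodic maximising measure, and we set
\[
\per(f)=\sup\{\#Z : Z \text{ is a maximising support of } f\}\in\N^*\cup\{\infty\}.
\]
Thus $\per(f)<p$ means that every ergodic maximising measure is carried by a periodic orbit of period less than $p$.

The earlier general results are qualitative. Following a conjecture of Yuan and Hunt \cite{YH}, periodic optimisation was proved to hold on an open dense set of Lipschitz functions by Contreras \cite{Contreras} for expanding maps, and by Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} for hyperbolic systems. Its prevalence, in the sense of \cite{HSY}, was obtained by Bochi and Zhang \cite{BZ} and by Ding, Li and Zhang \cite{DLZ} for functions on the full shift with super-exponentially small variations. Gao, Shen and Zhang \cite{GSZ} proved it for smooth functions over analytic expanding circle maps. Very recently, Hao, Koval and Li \cite{HKL} proved it for Lipschitz functions on subshifts of finite type with a standard metric, which is the closest result to ours. These theorems imply that the measure of $\{t:\per(f_t)\geq p\}$ tends to zero in typical families, but they state no rate. Finer information is available for special families whose maximising measures are Sturmian, such as $\cos 2\pi(x-t)$ over the doubling map, treated by Bousch \cite{Bousch}.

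Our setting is the following. For two sequences $x,y$, we write $x\wedge y$ for their longest common prefix, and $[w]$ is the cylinder defined by a word $w$.

\begin{defi}\label{defi:models}
We consider two models $(X,T,d,B)$, where $B$ is a Banach space of functions.
\begin{enumerate}
\item[(S)] $(X,T)$ is a one-sided subshift of finite type, given by a transition matrix, and $\varphi:X\to(0,\infty)$ is H\"older. The \emph{Gibbs environment} $\xi$ and the metric are
\[
\xi(w)=\max_{x\in[w]}\exp\big(-\varphi^{(|w|)}(x)\big),\qquad d(x,y)=\xi(x\wedge y)\quad(x\neq y),
\]
and $B=\Lip(X,d)$.
\item[(C)] $X=\T=\R/\Z$, $T$ is of class $C^{1+\gamma}$ for some $\gamma>0$, and $|T'|>1$. For some $\alpha\in(0,1]$, $d(x,y)=|x-y|^\alpha$, $\varphi=\alpha\log|T'|$ and $B=\Lip(X,d)$. When $\alpha=1$, one may also take $B=C^1(\T)$.
\end{enumerate}
In both cases, $\kappa>0$ is the minimum of $\int\varphi\,d\mu$ over the invariant probability measures.
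\end{defi}

In model (S), $B$ is the symbolic counterpart of the space $B^\xi_{\infty,\infty}$ of Barral and Seuret \cite{BS}. A constant potential gives the standard metric $\theta^{|x\wedge y|}$, with $e^{-\kappa}=\theta$.

For $k\geq1$, let $\mathcal F_k$ be the Banach space of the families $F=(f_t)_{t\in[0,1]^k}$ in $B$ such that
\[
\|F\|=\sup_t\|f_t\|_B+\sup_{t\neq t'}\frac{\|f_t-f_{t'}\|_\infty}{|t-t'|}<\infty,
\]
where $\R^k$ carries the supremum norm. For $g\in B$, put $F+g=(f_t+g)_t$.

\begin{defi}
A subset of $\mathcal F_k$ is \emph{$B$-prevalent} if it contains a Borel set $\mathcal P$ for which there is a symmetric, compactly supported probability measure $\vartheta$ on $B$ such that
\[
\vartheta(\{g: F+g\in\mathcal P\})=1\quad\text{for every }F\in\mathcal F_k .
\]
\end{defi}

Such a set is prevalent in $\mathcal F_k$. It also defines a prevalent subset of every Banach space $E$ with continuous inclusions $B\subset E\subset\mathcal F_k$. Examples are the space of affine families and, when $B=C^1(\T)$, the space $C^1(\T\times[0,1]^k)$. We denote by $\mathcal L^k$ the outer Lebesgue measure.

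\begin{theo}\label{theo:tail}
In both models, for a $B$-prevalent set of families $F\in\mathcal F_k$, there is $C>0$ such that for every $p\geq2$,
\[
\mathcal L^k\big(\{t\in[0,1]^k:\per(f_t)\geq p\}\big)\leq\exp\Big(-\kappa p+C\frac{p}{\log p}\Big).
\]
\end{theo}

For the doubling map and Lipschitz or $C^1$ families, the bound is $2^{-p+o(p)}$. The next theorem describes all the parameters, including the exceptional ones.

\begin{theo}\label{theo:all}
In both models, a $B$-prevalent set of families $F\in\mathcal F_k$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item The set $\{t:\per(f_t)=\infty\}$ has upper box dimension at most $k-1$.
\item There is $C>0$ such that, for every $t$ and every $s\geq2$, each maximising support of $f_t$ is covered by at most $ks/\kappa+Cs/\log s$ sets of $d$-diameter at most $e^{-s}$.
\item The closure of the union of the supports of all the maximising measures of all the $f_t$ has zero topological entropy.
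\end{enumerate}
\end{theo}

For $k=1$, item (i) is the second prediction of Hunt and Ott. For a standard metric, item (ii) says that a maximising support has at most $kn+o(n)$ words of length $n$. When $k=1$, this is asymptotically the least complexity that an infinite subshift can have.

The exponent in Theorem \ref{theo:tail} cannot be increased in general, because a prevalent set is dense.

\begin{theo}\label{theo:sharp}
Consider either the full shift on at least two symbols with the metric $\theta^{|x\wedge y|}$, or the doubling map with the metric $|x-y|^\alpha$ and $\theta=2^{-\alpha}$. Let $B=\Lip(X,d)$. For every $F$ in a non-empty open subset of $\mathcal F_k$ and every large $p$,
\[
\mathcal L^k\big(\{t:\per(f_t)\geq p\}\big)\geq p^{-3}\theta^p=p^{-3}e^{-\kappa p}.
\]
\end{theo}

Recall that the rotation set of $\Phi\in B^m$ is the convex set of the vectors $\int\Phi\,d\mu\in\R^m$, with $\mu$ invariant. A measure is \emph{extremal} when its vector is an extreme point of this set. Bochi \cite[Section 2]{Bochi} asked whether the first property below is typical, and suggested that the curvature of a typical rotation set is concentrated at periodic corners.

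\begin{coro}\label{coro:rot}
Let $m\geq2$. In both models, for a prevalent $\Phi\in B^m$, the closure of the union of the supports of the extremal measures has zero topological entropy. Moreover, for every unit vector $v$ outside a set of upper box dimension at most $m-2$, the maximum of $\langle v,\cdot\rangle$ on the rotation set is attained at the average of $\Phi$ along a periodic orbit.
\end{coro}

The Gibbs setting comes from the work of Rible and Seuret \cite{RS} on traces in the spaces $B^\xi_{\infty,q}$. They perturb by a \emph{saturating function}, whose coefficients have the largest size allowed by the environment up to a polynomial factor. They split it along arithmetic progressions of generations, so that each coordinate of the perturbation can be read at its own scales. The volume of the bad perturbations is then bounded by a product, which is small enough to be summed over all possible locations. The Borel--Cantelli lemma and Fubini's theorem conclude. Our proof resembles this scheme, the $f_t$ being the traces of a function on $X\times[0,1]^k$. Random series indexed by cylinders were brought into ergodic optimisation in \cite{BZ}, and are also used in \cite{DLZ,HKL}.

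Here the locations are invariant sets instead of dyadic cubes, and the product has to be computed. A function is cohomologous to a constant on each of its maximising supports $Z$. At scale $e^{-s}$, this imposes one linear condition for each independent cycle, beyond the first, of a graph describing $Z$. An Euler characteristic count shows that the number of these conditions, integrated over $s$, is at least $\kappa\,\#Z-O(1)$. This is the origin of the exponent. We prove that almost all the conditions persist over enough scales to be felt by the perturbation, and that the number of relevant graphs is subexponential.

Section \ref{sec:words} contains the deterministic facts on words and graphs. The saturating function is built in Section \ref{sec:sat}, where it gives a first bound on the complexity. Theorems \ref{theo:tail} and \ref{theo:all} are proved in Section \ref{sec:prev} for model (S), and in Section \ref{sec:circle} for model (C), together with Corollary \ref{coro:rot}. Section \ref{sec:sharp} is devoted to Theorem \ref{theo:sharp}. The spaces $C^r$ with $r>1$ are not covered by our results, see Section \ref{sec:further}.

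\section{Environments, words and Rauzy graphs}\label{sec:words}

\subsection{Sub-actions and normalised environments}

The following lemma is classical \cite{Bousch,CLT}. We recall its proof, since our metrics are not the usual ones. Throughout, $C$ denotes a constant that may change from line to line.

\begin{lemme}\label{lem:mane}
In both models, for every $f\in\Lip(X,d)$ there is a function $u$ such that $\Lip(u)\leq C\Lip(f)$ and $f\leq\beta(f)+u\circ T-u$. Equality holds on every maximising support.
\end{lemme}

\begin{proof}
Assume that $\beta(f)=0$, and let $u(x)=\sup\{f^{(n)}(y):n\geq0,\ T^ny=x\}$. Then $u\geq0$ and $u\circ T\geq u+f$.

In model (S), move repeatedly from a letter to its last occurrence. This cuts any word into a bounded number of single letters and of words that can be repeated periodically. Comparison with the corresponding periodic orbits gives $u\leq C\Lip(f)$. Two points with the same first letter have the same inverse branches, which contract $d$ by a factor at most $e^{-\min\varphi}$ at each step. The bound on $\Lip(u)$ follows.

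In model (C), contraction of the inverse branches shows that $u_n(x)=\max_{T^ny=x}f^{(n)}(y)$ satisfies $\Lip(u_n)\leq C\Lip(f)$. Also $\min u_n\leq0$, since otherwise $\beta(f)>0$. So $u=\sup_nu_n$ is finite and satisfies the same bound.

The last assertion follows by integrating the inequality.
\end{proof}

Let $\Sigma$ be a subshift on $A\geq2$ letters, that is, a non-empty compact set of one-sided sequences with $T\Sigma\subset\Sigma$. Let $W(\Sigma)$ be the set of its words, including the empty word $\varnothing$, and $W_n(\Sigma)$ the set of those of length $n$. A \emph{normalised environment} is a map $\chi:W(\Sigma)\to\R_+$ such that $\chi(\varnothing)=0$ and, for some $K\geq1$,
\begin{equation}\label{eq:env}
\kappa\leq\chi(aw)-\chi(w)\leq K,\qquad \kappa\leq\chi(wa)-\chi(w)\leq K,
\end{equation}
whenever $a$ is a letter and the words involved belong to $W(\Sigma)$. In particular $\kappa|w|\leq\chi(w)\leq K|w|$.

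In either model, apply Lemma \ref{lem:mane} to $-\varphi$, with a metric for which $\varphi$ is Lipschitz. This gives a H\"older function $\widetilde\varphi\geq\kappa$ cohomologous to $\varphi$. In model (S), set
\begin{equation}\label{eq:chi}
\chi(w)=\min_{[w]}\widetilde\varphi^{(|w|)}.
\end{equation}
By bounded distortion, $\chi$ satisfies \eqref{eq:env}, and $e^{-\chi}$ is comparable to $\xi$.

\smallskip
\textbf{Until the end of Section \ref{sec:prev}, $\Sigma$ is any subshift with a normalised environment $\chi$, the metric is $d(x,y)=e^{-\chi(x\wedge y)}$, and $B=\Lip(\Sigma,d)$.} We fix a point $x_w\in[w]$ for each $w\in W(\Sigma)$. An \emph{ergodic support} is the support $Z\subset\Sigma$ of an ergodic measure. Some point of $Z$ contains every word of $Z$ infinitely often, so these words can be extended on both sides in $W(Z)$.

\begin{defi}
Let $F\in\mathcal F_k$ and $M\geq\|F\|$. We denote by $\mathcal Z_M(t)$ the set of the ergodic supports $Z$ for which there exist $\beta\in\R$ and $u:\Sigma\to\R$, with $\Lip(u)\leq M$, such that
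\begin{equation}\label{eq:calib}
f_t\leq\beta+u\circ T-u\ \text{ on }\Sigma,\quad\text{with equality on }Z.
\end{equation}
\end{defi}

\subsection{Rauzy graphs in an environment}

Fix an ergodic support $Z$. In the rest of this section, words and cylinders are those of $Z$. For $s>0$, let $D_s=\{w:\chi(w)<s\}$. Let $V_s$ be the set of the words outside $D_s$ whose proper prefixes all lie in $D_s$, and let
\[
E_s=\{av\in W(Z): a\text{ is a letter},\ v\in V_s\}.
\]
The cylinders of $V_s$ partition $Z$, as do those of $E_s$, and these partitions become finer as $s$ increases.

A word $e=av\in E_s$ has a unique prefix $e^-$ in $V_s$. We view it as an edge from $e^-$ to $e^+=v$, labelled by $a$. The resulting directed graph $G_s$ is strongly connected, since some orbit traces a path that uses every edge infinitely often. The set of words $E_s$ determines all the graphs $G_\sigma$ with $\sigma\leq s$, by taking prefixes. Put
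\[
N_Z(s)=\#V_s,\qquad b_Z(s)=\#E_s-\#V_s,\qquad I_Z(s)=\int_0^s b_Z(\sigma)\,d\sigma .
\]
The index $Z$ is often omitted.

\begin{lemme}\label{lem:euler}
One has $b\geq0$, and the following holds for all $s>0$ and $n,p\geq1$.
\begin{enumerate}[label=(\roman*)]
\item $\kappa(N(s)-A)\leq I(s)\leq KN(s+K)$.
\item $\#W_n(Z)\leq N(Kn)$ and $N(s)\leq\#W_{\lceil s/\kappa\rceil}(Z)$.
\item If $\#Z\geq p$, then $I(Kp)\geq\kappa(p-A)$. If $\#Z>N(s)$, then $I(s)\geq s$.
\end{enumerate}
\end{lemme}

\begin{proof}
Let $r(w)+1$ be the number of one-letter right extensions of $w$, and let $w'$ be the word $w$ deprived of its first letter. A finite rooted tree of words with set of internal nodes $D$ has $1+\sum_{w\in D}r(w)$ leaves. The sets $W_n(Z)$, $V_s$ and $E_s$ are the leaves obtained for $D=\{w:|w|<n\}$, $D=D_s$ and $D=\{\varnothing\}\cup\{w\neq\varnothing:\chi(w')<s\}$ respectively. This proves (ii), and gives
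\begin{equation}\label{eq:b}
b(s)=\sum_{w\neq\varnothing}r(w)\,\one_{(\chi(w'),\chi(w)]}(s).
\end{equation}
The intervals in \eqref{eq:b} have length between $\kappa$ and $K$. Such an interval is contained in $(0,s)$ if $w\in D_s$, and meets $(0,s)$ only if $w\in D_{s+K}$. Since $1+r(\varnothing)\leq A$, (i) follows.

If $r(w)\geq1$, the same is true for every suffix of $w$. Hence $\#W_n(Z)$ increases strictly until it reaches $\#Z$. So $\#Z\geq p$ implies $N(Kp)\geq\#W_p(Z)\geq p$, and (i) applies. If $\#Z>N(s)$, two distinct points lie in one cylinder of $V_s$. Their longest common prefix $w$ satisfies $r(w)\geq1$ and $\chi(w)\geq s$. The suffixes of $w$ then show that $b\geq1$ on $(0,s]$.
\end{proof}

\subsection{Persistence of the cycles}

We identify $\R^{V_s}$ and $\R^{E_s}$ with spaces of locally constant functions on $Z$, and set
\[
\mathcal C_s=\{\beta+U\circ T-U:\beta\in\R,\ U\in\R^{V_s}\}\subset\R^{E_s}.
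\]
Such a function takes the value $\beta+U(e^+)-U(e^-)$ on the edge $e$. For $s<s'$, let $\rho(s,s')$ be the codimension of $\R^{E_s}\cap\mathcal C_{s'}$ in $\R^{E_s}$. It counts the conditions that the graph $G_{s'}$ imposes on functions defined at scale $s$.

The \emph{extension graph} of a word $v$ is the bipartite graph whose vertices are the left and the right one-letter extensions of $v$, with an edge $(a,a')$ whenever $ava'\in W(Z)$. Let $c(v)+1$ be its number of connected components. Extension graphs are known to govern the evolution of Rauzy graphs \cite{Cassaigne,Berthe}, and we need the following form of this principle.

\begin{lemme}\label{lem:rank}
For $0<s<s'$, one has $\rho(s,s')\geq b(s)-\sum_{v\in D_{s'}\setminus D_s}c(v)$.
\end{lemme}

\begin{proof}
Let $\mathcal K=\{U\in\R^{V_{s'}}:U\circ T-U\in\R^{E_s}\}$. The map $(\beta,U)\mapsto\beta+U\circ T-U$ sends $\R\times\mathcal K$ onto $\R^{E_s}\cap\mathcal C_{s'}$ and vanishes at $(0,1)$. So $\rho(s,s')\geq\#E_s-\dim\mathcal K$.

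List $D_{s'}\setminus D_s$ as $v_1,\dots,v_n$, with $\chi(v_i)$ non-decreasing. Let $\mathcal K_i$ be the space of those $U\in\mathcal K$ that are constant on $[w]$ for every $w\notin D_s\cup\{v_1,\dots,v_i\}$. Then $\mathcal K_n=\mathcal K$ and $\dim\mathcal K_0\leq\#V_s$.

Let $U\in\mathcal K_i$. By \eqref{eq:env}, $U$ is constant on each $[av_i]$ and on each $[v_ia']$. The function $U\circ T-U$ is also constant on $[av_i]$, because $av_i$ has a prefix in $E_s$. Hence $U\circ T$ is constant on $[av_i]$. It follows that the value of $U$ on $[v_ia']$ depends only on the component of $a'$ in the extension graph of $v_i$. If these $c(v_i)+1$ values agree, then $U\in\mathcal K_{i-1}$. Therefore $\dim\mathcal K_i\leq\dim\mathcal K_{i-1}+c(v_i)$.
\end{proof}

Few long words have a disconnected extension graph. The next lemma is an entropy version of the bounds on irreducible longest common prefixes due to K\"arkk\"ainen, Manzini and Puglisi \cite{KMP} and to Kempa and Kociumaka \cite{KK}.

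\begin{lemme}\label{lem:entropy}
Let $s>0$, $\ell\in\N^*$ and $N'=N(s+K\ell)$. Then
\[
\sum_{v\in D_s,\ |v|\geq\ell}c(v)\leq\frac{N'\log_2N'}{\ell}.
\]
\end{lemme}

\begin{proof}
Choose one point in each cylinder of $V_{s+K\ell}$, and let $x=x_1x_2\cdots$ be uniformly distributed among these $N'$ points. Write $x_i^j=x_i\cdots x_j$, and let $\MI$ be the mutual information in base $2$. By the chain rule, for every $m>\ell$,
\begin{equation}\label{eq:chain}
\sum_{i=1}^{\ell}\sum_{j=\ell+1}^{m}\MI\big(x_i;x_j\mid x_{i+1}^{j-1}\big)=\MI\big(x_1^\ell;x_{\ell+1}^m\big)\leq\log_2N'.
\end{equation}

Fix $i\leq\ell$ and $v\in D_s$ with $|v|\geq\ell$, and let $j=i+|v|+1$. Each word $ava'$ extends to a word $wava'$ with $|w|=i-1$. Since $\chi(wav)<s+K\ell$, the cylinder $[wava']$ contains one of the chosen points.

On the event $x_{i+1}^{j-1}=v$, the pair $(x_i,x_j)$ is an edge of the extension graph of $v$. Its component is a function of $x_i$ alone, and also of $x_j$ alone. So the conditional mutual information is at least the entropy of this component. Let $n_0\geq\dots\geq n_{c(v)}\geq1$ be the numbers of chosen points that give the different components, and let $n_*$ be their sum. The contribution of $v$ to the term $(i,j)$ of \eqref{eq:chain} is at least
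\[
\sum_{l=0}^{c(v)}\frac{n_l}{N'}\log_2\frac{n_*}{n_l}\geq\frac{c(v)}{N'},
\]
because $n_l\leq n_*/2$ for $l\geq1$. It remains to sum over $i$ and $v$, with $m$ large.
\end{proof}

\section{A random saturating function}\label{sec:sat}

\subsection{Construction}

Let $(\omega_w)$ be independent random variables, uniformly distributed on $[-1,1]$. Define
\begin{equation}\label{eq:sat}
\mathscr G=\sum_{w\in W(\Sigma)\setminus\{\varnothing\}}Y_w\one_{[w]},\qquad Y_w=|w|^{-2}e^{-\chi(w)}\omega_w .
\end{equation}
The sum of the terms with $|w|=n$ has norm at most $3n^{-2}$ in $B$. Hence $\mathscr G$ depends continuously on $(\omega_w)$ for the product topology, and its law is a symmetric, compactly supported measure on $B$. All our probability estimates rest on the following remark.

\begin{lemme}\label{lem:volume}
Let $Y\in\R^n$ have independent coordinates, uniform on intervals of length at least $2a$. Let $z_1,\dots,z_\rho\in\Z^n$ be linearly independent, and let $y_1,\dots,y_\rho\in\R$. Then
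\[
\Prob\big(|\langle z_l,Y\rangle-y_l|\leq\varepsilon\text{ for all }l\big)\leq(\varepsilon/a)^\rho .
\]
\end{lemme}

\begin{proof}
Select $\rho$ coordinates on which the $z_l$ have a non-zero determinant, and condition on the others. This determinant is an integer, so the admissible region has volume at most $(2\varepsilon)^\rho$. The density is at most $(2a)^{-\rho}$.
\end{proof}

\subsection{A first upper bound for the complexity}

The next proof is a higher-rank variant of the isolation lemma \cite{MVV}. Word frequencies along nearly optimal orbits are used for a similar purpose, for a single function, in \cite{HKL}. Here the bound has to hold for all parameters at once.

For $s>0$, cut $[0,1]^k$ into $\lceil e^s\rceil^k$ equal closed cubes, called the \emph{cubes of order $s$}.

\begin{prop}\label{prop:apriori}
There is a Borel set $\mathcal P_1\subset\mathcal F_k$ such that, for every $F\in\mathcal F_k$, almost surely $F+\mathscr G\in\mathcal P_1$, and such that the following holds for all $F\in\mathcal P_1$ and $M\geq\|F\|$.
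\begin{enumerate}[label=(\roman*)]
\item For $s$ large enough, $\log N_Z(s)\leq s^{1/10}$ for every $t$ and every $Z\in\mathcal Z_M(t)$.
\item The closure of the union of all these sets $Z$ has zero topological entropy.
\end{enumerate}
\end{prop}

\begin{proof}
Fix integers $K_0$ and $R$ such that
\[
\kappa K_0/4\geq K+\log A+2,\qquad \kappa R/4\geq2\log A+k\kappa+1 .
\]
For integers $q\geq2K_0$ and $n\geq1$, put $m=K_0n$ and $J=qn$. For $w\in W_J(\Sigma)$ and $f\in C(\Sigma)$, let $\mathcal E_f(w)=f^{(J-m)}(x_w)$. Let $\nu(w)\in\{0,\dots,J\}^{W_n(\Sigma)}$ count the occurrences of each word of length $n$ that start at one of the first $J-m$ positions of $w$.

Given $v,\tilde v\in W_m(\Sigma)$, consider the words of $W_J(\Sigma)$ with prefix $v$ and suffix $\tilde v$. Let $\Opt_f(v,\tilde v)$ be the set of those at which $\mathcal E_f$ is within $e^{-\kappa m/2}$ of its maximum over these words. We say that $f$ has a \emph{$(q,n)$-tie} if $\nu(\Opt_f(v,\tilde v))$ has affine dimension at least $R$ for some $v,\tilde v$. This is a closed condition on $f$.

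Let $\mathcal P_1$ be the set of the families such that, for every $q$ and all large $n$, $f_t$ has no $(q,n)$-tie when $t$ is the centre of a cube of order $\kappa m$. This set is Borel.

\smallskip
\underline{Step 1: ties are unlikely.} Fix $f$. If $f+\mathscr G$ has a tie, there are $v,\tilde v$, a set $H\subset W_n(\Sigma)$ of $R$ words, and affinely independent vectors $z_0,\dots,z_R\in\{0,\dots,J\}^H$ of the form $\nu(w)|_H$ with $w\in\Opt_{f+\mathscr G}(v,\tilde v)$.

Fix these data. Let $Y\in\R^H$ be the vector of the coefficients of $\mathscr G$ indexed by $H$, and condition on all the others. Then $\mathcal E_{f+\mathscr G}(w)=\mathcal E'(w)+\langle\nu(w)|_H,Y\rangle$, where $\mathcal E'$ does not depend on $Y$. Let $y_l$ be the maximum of $\mathcal E'(w)$ over the words with prefix $v$, suffix $\tilde v$ and $\nu(w)|_H=z_l$. The tie forces the $R+1$ numbers $y_l+\langle z_l,Y\rangle$ to be within $e^{-\kappa m/2}$ of each other.

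Lemma \ref{lem:volume}, applied to the vectors $z_l-z_0$, therefore bounds the probability of a tie by
\[
A^{2m}A^{nR}(J+1)^{R(R+1)}\big(n^2e^{Kn}e^{-\kappa m/2}\big)^R\leq(J+1)^{R(R+1)}e^{-(k\kappa+1)m}.
\]
There are at most $2^ke^{k\kappa m}$ centres. By the Borel--Cantelli lemma, $F+\mathscr G\in\mathcal P_1$ almost surely.

\smallskip
\underline{Step 2: the words of $Z$ are nearly optimal.} Let $F\in\mathcal P_1$, $Z\in\mathcal Z_M(t)$ and $w\in W_J(Z)$. Call $v$ and $\tilde v$ the prefix and the suffix of $w$ of length $m$, and choose $z\in[w]\cap Z$. If $\tilde w\in W_J(\Sigma)$ has the same prefix and suffix, \eqref{eq:calib} gives
\[
\mathcal E_{f_t}(\tilde w)\leq f_t^{(J-m)}(z)+2Me^{-\kappa m}\leq\mathcal E_{f_t}(w)+(J+2)Me^{-\kappa m}.
\]
Let $t'$ be the centre of a cube of order $\kappa m$ containing $t$. Replacing $t$ by $t'$ changes each value of $\mathcal E$ by at most $JMe^{-\kappa m}$. Hence $w\in\Opt_{f_{t'}}(v,\tilde v)$ as soon as $n$ is large, uniformly in $t$ and $Z$.

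\smallskip
\underline{Step 3: counting.} In the absence of a tie, $\nu$ takes at most $(J+1)^R$ values on $\Opt_{f_{t'}}(v,\tilde v)$, since a projection on at most $R$ coordinates separates these values. Cut $w$ into $q$ blocks of length $n$. The last $K_0$ blocks form $\tilde v$, and the others lie in the support of $\nu(w)$, which has at most $J$ elements. So $\#\Opt_{f_{t'}}(v,\tilde v)\leq(J+1)^{R+q}$.

Summing over $t',v,\tilde v$, we find that the entropy in (ii) is at most $(k\kappa+2\log A)K_0/q$. As $q$ is arbitrary, (ii) follows.

For a single set $Z$, we sum only over $v,\tilde v\in W_m(Z)$, and obtain for large $n$
\[
\#W_{qn}(Z)\leq\big(\#W_{K_0n}(Z)\big)^2(qn+1)^{R+q}.
\]
Take $q=2^{20}K_0$ and $n=2^{20j}$. The numbers $\lambda_j=\log\#W_{2^{20j}K_0}(Z)$ satisfy $\lambda_{j+1}\leq2\lambda_j+Cj$ for large $j$, and $\lambda_j\leq2^{20j}K_0\log A$ for all $j$. Hence $\lambda_j\leq C2^j$ and $\log\#W_n(Z)\leq Cn^{1/20}$, with $C$ independent of $t$ and $Z$. Lemma \ref{lem:euler}(ii) gives (i).
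\end{proof}

\section{Prevalent distribution of the optimal period}\label{sec:prev}

\subsection{Prevalence of an auxiliary set}

For integers $S\geq2$ and $Q\geq\sqrt S$, let $\mathcal R(S,Q)$ be the set of the ergodic supports $Z$ such that
\begin{gather}
Q\leq I_Z(S)<Q+1,\qquad N_Z(S+\sqrt S)\leq2N_Z(S),\label{eq:R1}\\
\log N_Z(s)\leq s^{1/10}\quad\text{for all }s\geq\log S.\label{eq:R2}
\end{gather}
We say that $f\in C(\Sigma)$ is \emph{$S$-flat on $Z$ at scale $s$} if the vector $(f(x_e))_{e\in E_s}$ lies within $Se^{-s}$ of $\mathcal C_s$ in the supremum norm. Let $\mathcal O(S,Q)$ be the set of the functions that are $S$-flat on some $Z\in\mathcal R(S,Q)$ at all scales $s\leq S+\sqrt S$. This set is closed, because $E_{S+\sqrt S}$ takes finitely many values. Our main estimate is the following.

\begin{prop}\label{prop:key}
There is $C_0>0$ such that, for all large $S$, all $Q\geq\sqrt S$ and all $f\in C(\Sigma)$,
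\[
\Prob\big(f+\mathscr G\in\mathcal O(S,Q)\big)\leq\exp(-Q+C_0Q/\log Q).
\]
\end{prop}

We prove it in Section \ref{sec:key}, after drawing its consequences. Let $\Theta_F(S,Q)$ be the union of the cubes of order $S+\sqrt S$ whose centre $t$ satisfies $f_t\in\mathcal O(S,Q)$. Let $\mathcal P_2$ be the Borel set of the families $F$ such that, for all large $S$ and all $Q\geq\sqrt S$,
\begin{equation}\label{eq:P2}
\mathcal L^k(\Theta_F(S,Q))\leq\exp\big(-Q+(C_0+1)Q/\log Q\big).
\end{equation}
Proposition \ref{prop:key} bounds the expectation of $\mathcal L^k(\Theta_{F+\mathscr G}(S,Q))$. By Markov's inequality, \eqref{eq:P2} fails for $F+\mathscr G$ with probability at most $e^{-Q/\log Q}$. This is summable over the pairs $(S,Q)$ with $S\leq Q^2$. So $F+\mathscr G\in\mathcal P_1\cap\mathcal P_2$ almost surely, for every $F\in\mathcal F_k$.

\subsection{Proof of Theorems \ref{theo:tail} and \ref{theo:all} for subshifts}

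Fix $F\in\mathcal P_1\cap\mathcal P_2$ and $M\geq\|F\|$. Set $\delta(s)=\exp(-s-2s^{3/4})$ and
\[
\Omega(s,y)=\{t:I_Z(s)\geq y\text{ for some }Z\in\mathcal Z_M(t)\}.
\]

\begin{lemme}\label{lem:nbhd}
For $s$ large and $y\geq2\sqrt s$, the $\delta(s)$-neighbourhood of $\Omega(s,y)$ in $[0,1]^k$ has measure at most $\exp(-y+Cy/\log y)$.
\end{lemme}

\begin{proof}
Let $Z\in\mathcal Z_M(t)$ satisfy $I_Z(s)\geq y$, and put $S_i=\lceil s\rceil+i\lceil2\sqrt s\rceil$. If $N(S_{i+1})>2N(S_i)$ for all $0\leq i\leq s^{1/5}$, then $\log N(2s)\geq s^{1/5}\log2$, which contradicts Proposition \ref{prop:apriori}(i). So some integer $S\in[s,s+s^{3/4}]$ satisfies $N(S+\sqrt S)\leq2N(S)$. Let $Q=\lfloor I_Z(S)\rfloor$. Then $Q\geq y-1\geq\sqrt S$, and $Z\in\mathcal R(S,Q)$ by Proposition \ref{prop:apriori}(i) again.

Let $|t'-t|\leq\delta(s)$, and let $t''$ be the centre of a cube of order $S+\sqrt S$ containing $t'$. Then $|t''-t|\leq2e^{-S-\sqrt S}$. For $\sigma\leq S+\sqrt S$ and $e\in E_\sigma$, the equality in \eqref{eq:calib} at a point of $[e]\cap Z$ gives
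\[
\big|f_{t''}(x_e)-\beta-u(x_{e^+})+u(x_{e^-})\big|\leq5Me^{-\sigma}\leq Se^{-\sigma}.
\]
Thus $t'\in\Theta_F(S,Q)$. We conclude by summing \eqref{eq:P2} over $Q\geq y-1$ and over the possible values of $S$, of which there are at most $y^2$.
\end{proof}

\begin{prop}\label{prop:symbolic}
Let $F\in\mathcal P_1\cap\mathcal P_2$ and $M\geq\|F\|$, and put $\pi(t)=\sup\{\#Z:Z\in\mathcal Z_M(t)\}$. There is $C>0$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\mathcal L^k(\{\pi\geq p\})\leq\exp(-\kappa p+Cp/\log p)$ for every $p\geq2$;
\item the set $\{\pi=\infty\}$ has upper box dimension at most $k-1$;
\item $N_Z(s)\leq ks/\kappa+Cs/\log s$ for all $s\geq2$, all $t$ and all $Z\in\mathcal Z_M(t)$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to consider large $p$ and $s$. By Lemma \ref{lem:euler}(iii), $\{\pi\geq p\}\subset\Omega(Kp,\kappa(p-A))$. So (i) follows from Lemma \ref{lem:nbhd}.

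Since $N_Z(s)\leq A^{\lceil s/\kappa\rceil}$, Lemma \ref{lem:euler}(iii) also gives $\{\pi=\infty\}\subset\Omega(s,s)$ for every $s$. The $\delta(s)$-neighbourhood of this set therefore has measure at most $\delta(s)^{1-o(1)}$, which proves (ii).

Finally, let $Z\in\mathcal Z_M(t)$ and $y=I_Z(s)$. The set $\Omega(s,y)$ is not empty. If $y\geq2\sqrt s$, Lemma \ref{lem:nbhd} yields $\delta(s)^k\leq\exp(-y+Cy/\log y)$. In all cases $y\leq ks+Cs/\log s$, and Lemma \ref{lem:euler}(i) gives (iii).
\end{proof}

In model (S), Lemma \ref{lem:mane} provides $M$ such that, for every $t$, all the maximising supports of $f_t$ belong to $\mathcal Z_M(t)$. Proposition \ref{prop:symbolic} then gives Theorem \ref{theo:tail} and items (i) and (ii) of Theorem \ref{theo:all}. Returning from $e^{-\chi}$ to $\xi$ only shifts $s$ by a constant. By ergodic decomposition, the support of a maximising measure lies in the closure of the union of the maximising supports. So item (iii) follows from Proposition \ref{prop:apriori}(ii).

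\subsection{Proof of Proposition \ref{prop:key}}\label{sec:key}

Here the constants, and the meaning of ``$S$ large'', depend only on $A$, $\kappa$ and $K$. We may assume that $\mathcal R(S,Q)$ is not empty. Put
\[
L=(\log Q)^2,\qquad \ell=\lceil(\log Q)^4\rceil .
\]
Let $Z\in\mathcal R(S,Q)$. By Lemma \ref{lem:euler}(i) and \eqref{eq:R2}, one has $Q\leq KN(S+K)$, hence $\log Q\leq2S^{1/10}$. Also $K\ell\geq\log S$, since $S\leq Q^2$. Together with \eqref{eq:R1}, \eqref{eq:R2} and the lower bound in Lemma \ref{lem:euler}(i), this gives for large $S$
\begin{equation}\label{eq:sizes}
L+K\ell+K\leq\tfrac12\sqrt S,\qquad N(S+\sqrt S)\leq CQ,\qquad N(K\ell+K)\leq\sqrt Q .
\end{equation}

\smallskip
\underline{Step 1: the number of locations.} We claim that $E_{S+L}$ takes at most $\exp(CQ/\log Q)$ values as $Z$ ranges over $\mathcal R(S,Q)$.

One has $I(S+\sqrt S-K)\leq CQ$. So there is $s\in[S+L,S+\sqrt S-K]$ such that $b(s)\leq CQ/\sqrt S\leq CQ/\ell$. The graph $G_s$ has at most $CQ$ edges.

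If a path of $G_s$ goes from $v$ to $\tilde v$ and has label $w$, then by induction $v$ is a prefix of $w\tilde v$, and so is the first edge of the path. This has two consequences. First, the words of $E_{S+L}$ can be recovered as prefixes of the labels of the infinite paths. So it suffices to count the labelled graphs $G_s$ up to isomorphism. Second, the vertices are words of length at least $S/K\geq\ell$. So the label of any path of length at most $\ell$ is a prefix of a word of $W_\ell(Z)$.

The dictionary $W_\ell(Z)$ has at most $N(K\ell)\leq\sqrt Q$ elements, and can be chosen in at most $(A^\ell+1)^{\sqrt Q}$ ways. Being strongly connected, $G_s$ has an ear decomposition. It is built from one directed cycle by adding successively $b(s)$ directed paths, whose endpoints are already present and whose edges and inner vertices are new. We specify the number of ears, and the length and the endpoints of each. We then cut the label of each ear into blocks of length $\ell$ and at most one shorter block, and specify the blocks by words of the dictionary. Altogether this requires at most $CQ/\ell$ choices, each among at most $CQ$ possibilities. The logarithm of the number of graphs is thus at most
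\[
C\ell\sqrt Q+C(Q/\ell)\log Q\leq CQ/\log Q,
\]
which proves the claim.

Flatness at the scales $s\leq S+L$ depends on $Z$ only through $E_{S+L}$. It is therefore enough to fix $Z\in\mathcal R(S,Q)$, and to show that $f+\mathscr G$ is $S$-flat on $Z$ at all these scales with probability at most $\exp(-Q+CQ/\log Q)$.

\smallskip
\underline{Step 2: an arithmetic progression of scales.} For $\sigma\in[0,L)$, let $s_j=K\ell+\sigma+jL$, and let $n$ be the first index such that $s_n\geq S$. Then $s_n<S+L$. By Lemma \ref{lem:euler}(i) and \eqref{eq:sizes},
\[
\int_0^L\sum_{0\leq j<n}b(s_j)\,d\sigma=I(S)-I(K\ell)\geq Q-K\sqrt Q .
\]
Fix $\sigma$ such that $L\sum_{j<n}b(s_j)\geq Q-K\sqrt Q$, and put $\rho_j=\rho(s_j,s_{j+1})$. The words of $D_{s_n}\setminus D_{s_0}$ have length at least $\ell$, and $N(s_n+K\ell)\leq CQ$. So Lemmas \ref{lem:rank} and \ref{lem:entropy} give
\begin{equation}\label{eq:ranks}
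L\sum_{j<n}\rho_j\geq Q-K\sqrt Q-CL\,\frac{Q\log Q}{\ell}\geq Q-\frac{CQ}{\log Q}.
\end{equation}

\smallskip
\underline{Step 3: sampling the saturating function.} For $j<n$, let
\[
\mathscr G_j=\sum_{e\in E_{s_j}}Y_e\one_{[e]} .
\]
An edge $e\in E_{s_j}$ satisfies $s_j\leq\chi(e)<s_j+2K$ and $|e|\leq CS$. Since $L>2K$, the sets $E_{s_j}$ are disjoint, and the $\mathscr G_j$ are independent. Each coefficient of $\mathscr G_j$ is uniform on an interval of length at least $e^{-s_j}/(CS^2)$. Moreover $\|\mathscr G_j\|_\infty\leq e^{-s_j}$, because the cylinders $[e]$ are disjoint.

Condition on all the other coefficients, and write $f+\mathscr G=\widetilde f+\sum_{j<n}\mathscr G_j$. Let $H_j$ be the event that the values of $\widetilde f+\mathscr G_0+\dots+\mathscr G_j$ at the points $x_e$, $e\in E_{s_{j+1}}$, form a vector within $(S+2)e^{-s_{j+1}}$ of $\mathcal C_{s_{j+1}}$. Since $\sum_{i>j}\|\mathscr G_i\|_\infty\leq2e^{-s_{j+1}}$, flatness of $f+\mathscr G$ at scale $s_{j+1}$ implies $H_j$. The event $H_j$ depends only on $\mathscr G_0,\dots,\mathscr G_j$.

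The orthogonal complement of $\mathcal C_{s_{j+1}}$ consists of the divergence-free flows on $G_{s_{j+1}}$ with total mass zero. In a strongly connected graph, the divergence-free flows are spanned by the indicators $\one_\Gamma$ of the simple directed cycles. Fix one such cycle $\Gamma_0$. The complement is then spanned by the integer vectors
\[
z_\Gamma=|\Gamma_0|\one_\Gamma-|\Gamma|\one_{\Gamma_0},\qquad \|z_\Gamma\|_1\leq2N(s_{j+1})^2\leq CQ^2 .
\]
Restricted to $\R^{E_{s_j}}\subset\R^{E_{s_{j+1}}}$, the forms $\langle z_\Gamma,\cdot\rangle$ still have integer coefficients. Their common kernel is $\R^{E_{s_j}}\cap\mathcal C_{s_{j+1}}$, so $\rho_j$ of them are linearly independent. On $H_j$, the value of each form at $(Y_e)_{e\in E_{s_j}}$ lies within $CQ^2Se^{-s_{j+1}}$ of a number determined by $\widetilde f,\mathscr G_0,\dots,\mathscr G_{j-1}$. Lemma \ref{lem:volume} and $S\leq Q^2$ give
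\[
\Prob(H_j\mid\mathscr G_0,\dots,\mathscr G_{j-1})\leq\big(CQ^2S^3e^{-L}\big)^{\rho_j}\leq\big(Q^9e^{-L}\big)^{\rho_j}.
\]
Multiplying these bounds and using \eqref{eq:ranks}, we obtain
\[
\Prob\Big(\bigcap_{j<n}H_j\Big)\leq\exp\Big(-\Big(1-\frac9{\log Q}\Big)L\sum_{j<n}\rho_j\Big)\leq\exp\Big(-Q+\frac{CQ}{\log Q}\Big).
\]
With Step 1, this proves Proposition \ref{prop:key}.\qed

\section{Expanding circle maps and rotation sets}\label{sec:circle}

In model (C), indicators of cylinders are not continuous. We avoid this difficulty by confining all the maximising supports to finitely many totally disconnected invariant sets.

\subsection{Saturating functions on the circle}

For a non-empty open arc $\Delta$ with rational endpoints, let
\[
\Lambda_\Delta=\{x\in\T:T^nx\notin\Delta\text{ for all }n\geq0\}.
\]
Empty sets $\Lambda_\Delta$ play no role and are ignored. The set $\Lambda_\Delta$ is compact and forward invariant. It contains no arc, since every arc has an iterate that covers $\T$. Cover it by finitely many disjoint closed arcs, so short that $T$ maps each of them injectively onto an arc of length less than $1/2$. Itineraries then identify $\Lambda_\Delta$ with a subshift, on which \eqref{eq:chi} defines a normalised environment with the constant $\kappa$ of the model.

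If $x,y\in\Lambda_\Delta$ and $|x\wedge y|=n$, then $T^n$ maps the short arc from $x$ to $y$ diffeomorphically onto an arc whose length is bounded below. By bounded distortion,
\begin{equation}\label{eq:distortion}
C^{-1}e^{-\chi(x\wedge y)}\leq|x-y|^\alpha\leq Ce^{-\chi(x\wedge y)},
\end{equation}
with $C$ depending on $\Delta$. In particular, restriction maps $B$ continuously into the Lipschitz space of this subshift.

Let $r_w=c\,e^{-\chi(w)/\alpha}$. By \eqref{eq:distortion}, if $c>0$ is small, the $r_w$-neighbourhoods of the cylinders $[w]$ of a given length are pairwise disjoint in $\T$. Choose a smooth function $\psi_w:\T\to[0,1]$, equal to $1$ on $[w]$, supported in this neighbourhood, and such that $|\psi_w'|\leq C/r_w$. The functions $e^{-\chi(w)}\psi_w$ are bounded in $B$. As their supports are disjoint,
\[
\Big\|\sum_{|w|=n}Y_w\psi_w\Big\|_B\leq Cn^{-2}.
\]
So $\mathscr G_\Delta=\sum_wY_w\psi_w$ has a compactly supported law in $B$, and its restriction to $\Lambda_\Delta$ is the saturating function \eqref{eq:sat}.

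\subsection{Proof of Theorems \ref{theo:tail} and \ref{theo:all} on the circle}

Fix distinct periodic orbits $O_0,\dots,O_{k+1}$. For $1\leq i\leq k+1$, let $\zeta_i$ be a smooth function equal to $1$ on $O_i$ and to $0$ on the other chosen orbits. Let $\vartheta$ be the law of
\[
g=\sum_{i=1}^{k+1}\omega_i\zeta_i+\sum_\Delta\varepsilon_\Delta\mathscr G_\Delta .
\]
Here the $\omega_i$ are uniform on $[-1,1]$, all the terms are independent, and the $\varepsilon_\Delta>0$ are small enough for the series to converge normally in $B$. The measure $\vartheta$ is symmetric and compactly supported.

Let $\mathcal P$ be the Borel set of the families $F$ with the two following properties.
\begin{enumerate}[label=(\alph*)]
\item No $f_t$ has the same average on all the orbits $O_0,\dots,O_{k+1}$.
\item For every $\Delta$, the restriction of $\varepsilon_\Delta^{-1}F$ to $\Lambda_\Delta$ belongs to the set $\mathcal P_1\cap\mathcal P_2$ of this subshift.
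\end{enumerate}
Let $F\in\mathcal F_k$. The differences between the averages of $f_t$ on $O_i$ and on $O_0$ define a Lipschitz map from $[0,1]^k$ to $\R^{k+1}$, whose image has measure zero. Conditioning on the $\mathscr G_\Delta$, one deduces that $F+g$ satisfies (a) almost surely. Conditioning on all the terms except $\mathscr G_\Delta$, one obtains (b) for each $\Delta$. Hence $F+g\in\mathcal P$ almost surely.

Let now $F\in\mathcal P$. We claim that there are finitely many arcs $\Delta$ such that each maximising support of each $f_t$ lies in one of the corresponding sets $\Lambda_\Delta$. Otherwise, enumerate the rational arcs. For every $n$, some $f_{t_n}$ has a maximising support that meets the first $n$ of them. Let $u_n$ be given by Lemma \ref{lem:mane} for $f_{t_n}$, with $u_n(0)=0$. Along a subsequence, $t_n\to t$ and $u_n\to u$ uniformly. Since the supports become dense, $f_t=\beta(f_t)+u\circ T-u$ on $\T$. This contradicts (a).

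By Lemma \ref{lem:mane} and \eqref{eq:distortion}, for each of these arcs there is $M$ such that the maximising supports of $f_t$ contained in $\Lambda_\Delta$ belong to the set $\mathcal Z_M(t)$ of the family in (b). Propositions \ref{prop:symbolic} and \ref{prop:apriori}(ii) apply to this family. Their conclusions are stable under finite unions, and the theorems follow as in model (S).\qed

\subsection{Proof of Corollary \ref{coro:rot}}

Every extremal measure maximises $\langle v,\Phi\rangle$ for some $v$ with $\|v\|_\infty=1$. On each of the $2m$ faces $\{v_i=\pm1\}$ of the cube, the functions $\langle v,\Phi\rangle$ form a family in $\mathcal F_{m-1}$, which depends continuously on $\Phi$. Add to the coordinates of $\Phi$ independent functions $g_1,\dots,g_m$ of law $\vartheta$. Conditionally on the $g_j$ with $j\neq i$, the family on the face $\{v_i=\pm1\}$ is translated by $\pm g_i$. So, almost surely, all the $2m$ families satisfy Theorem \ref{theo:all}. Items (iii) and (i) give the two assertions.\qed

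\section{Optimality of the exponent}\label{sec:sharp}

We prove Theorem \ref{theo:sharp}. On the shift, let $o=0^\infty$ and $z_j=0^{j-1}10^\infty$. On the circle, let $o=0$ and $z_j=2^{-j}$. In both cases $Tz_{j+1}=z_j$ and $Tz_1=To=o$. Moreover $d(z_j,o)$ is comparable to $\theta^j$, and $d(z_i,z_j)$ is comparable to $\theta^{\min(i,j)}$ for $i\neq j$. Put $\Lambda=\{o,z_1,z_2,\dots\}$, and define a continuous linear form on $B$ by
\[
\eta(h)=\sum_{j\geq1}\big(h(z_j)-h(o)\big).
\]

There is $c_0>0$ such that every periodic orbit other than $\{o\}$, of period less than $p$, has a point at distance at least $c_0\theta^p$ from $\Lambda$. On the shift, take a point that begins with a non-zero letter, and note that this letter occurs again among the first $p$ positions. On the circle, take a point of the orbit in $[1/3,2/3]$, and note that its denominator is odd and less than $2^p$.

\begin{lemme}\label{lem:sharp}
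There is $\varepsilon>0$ such that, if $\Lip(h)<\varepsilon$ and $0<\eta(h)<c_0\theta^p/(2p)$, then $f=h-d(\cdot,\Lambda)$ satisfies $\per(f)\geq p$.
\end{lemme}

\begin{proof}
Set $u(o)=0$ and $u(z_j)=\sum_{i>j}(h(z_i)-h(o))$. Then $\Lip(u)\leq C\varepsilon$ on $\Lambda$, and $u$ extends to $X$ with the same constant. The function $H=h-h(o)+u-u\circ T$ equals $\eta(h)$ at $z_1$ and vanishes elsewhere on $\Lambda$. If $\varepsilon$ is small, then $\Lip(H)\leq1/2$. So $f-f(o)$ is cohomologous to
\[
H-d(\cdot,\Lambda)\leq\eta(h)-\tfrac12d(\cdot,\Lambda).
\]
This function has a negative average on every orbit of period less than $p$ other than $\{o\}$. Hence none of these orbits is maximising.

Consider next the orbit of $(0^{n-1}1)^\infty$, or of $1/(2^n-1)$ on the circle. Its points lie within $C\theta^n$ of $z_n,\dots,z_1$ respectively. The sum of $H-d(\cdot,\Lambda)$ along it is $\eta(h)+O(n\theta^n)$, which is positive for large $n$. So $\{o\}$ is not maximising either.
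\end{proof}

Consider the families $f_t=h_t-d(\cdot,\Lambda)$ in $\mathcal F_k$ such that
\[
\sup_t\Lip(h_t)<\varepsilon,\qquad \sup_{t_1=0}\eta(h_t)<0<\inf_{t_1=1}\eta(h_t).
\]
They form an open set, which is not empty because $\eta\neq0$. Splitting the series that defines $\eta$ at the index $n$ gives
\begin{equation}\label{eq:modulus}
|\eta(h_t)-\eta(h_{t'})|\leq C\big(n|t-t'|+\theta^n\big)\quad\text{for every }n\geq1 .
\end{equation}
In particular $t\mapsto\eta(h_t)$ is continuous. For large $p$, every segment crossing $[0,1]^k$ in the first direction therefore contains a point where $\eta(h_t)=c_0\theta^p/(4p)$. By \eqref{eq:modulus} with $n=2p$, Lemma \ref{lem:sharp} applies to all the parameters within $p^{-3}\theta^p$ of this point. Fubini's theorem completes the proof of Theorem \ref{theo:sharp}.\qed

\section{Further investigations}\label{sec:further}

The experiments of Hunt and Ott involve smooth functions, and our theorems do not cover the spaces $C^r$ with $r>1$. In these spaces, the coefficients of a saturating function are much smaller than the oscillations of a sub-action at the same scale, so the gain $e^{-L}$ of Section \ref{sec:key} is lost. Transversality estimates such as those of \cite{GSZ} might replace it.

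It would also be interesting to treat non-conformal expanding maps and Anosov diffeomorphisms, for which the distance between two points is no longer determined by a word. Finally, Theorems \ref{theo:tail} and \ref{theo:sharp} leave open whether the factor $\exp(Cp/\log p)$ can be replaced by a power of $p$.

\end{document}
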